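# The Humphreys–Verma conjecture is false in every odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Humphreys–Verma conjecture (1973) asserts that every projective indecomposable module for a Frobenius kernel $G_r$ of a simple, simply connected algebraic group $G$ extends to $G$. We show that it fails for $\mathrm{Sp}_{2n}$ in characteristic $p$, for every odd prime $p$, every $n\ge p+1$ and every $r\ge1$. For $n=p+1$, our modules do not even extend to $G_{r+1}$ or to Westaway's higher universal enveloping algebra $U^{[r]}(G)$. It follows that Donkin's tilting module conjecture fails in every odd characteristic. We also show that Jantzen's question on $p$-filtrations has a negative answer already at the level of characters.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Write $\mathfrak g$ for its Lie algebra, $h$ for its Coxeter number, and $G_r$ for its $r$-th Frobenius kernel. Let $X_r$ be the set of $p^r$-restricted dominant weights, with $X_0=\{0\}$.

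By theorems of Curtis and Steinberg, the simple $G_r$-modules are the restrictions of the simple $G$-modules $L(\mu)$ with $\mu\in X_r$. Let $Q_r(\mu)$ be the projective cover of $L(\mu)$ over $G_r$. It is also the injective hull.

**Conjecture** (Humphreys–Verma [HV]). *Every $Q_r(\mu)$ is the restriction of a rational $G$-module.*

Westaway [W1, W2] constructed Hopf algebras $U^{[r]}(G)$ containing $\operatorname{Dist}(G_r)$, whose central reductions $U^{[r]}_\chi(G)$ deform $\operatorname{Dist}(G_{r+1})$. His Steinberg decomposition [W2] rests on the fact that simple $G_r$-modules extend to $U^{[r]}(G)$. The same statement for projective $G_r$-modules is a weak form of the conjecture.

### Previous results

* The conjecture was proved for $p\ge 3h-3$ by Ballard [Ba] and for $p\ge 2h-2$ by Jantzen [J80]. The best general bound, $p\ge 2h-4$, is due to Bendel, Nakano, Pillen and Sobaje [BNPS3].
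* It holds in rank at most two, in type $A_3$, and in type $A_4$ for $p=2$; see [BNPS1, BNPS4]. The last rank two case, $G_2$ with $p=2$, was settled by Donkin and Geranios [DG].
* Some nonzero multiple $Q_r(\mu)^{\oplus d}$ always extends to $G$; see Parshall and Scott [PS]. Obstruction theories for the extension problem are developed in [PS, RW].
* Donkin's stronger *tilting module conjecture* [Do] predicts that $Q_r(\mu)$ extends to a tilting module. Counterexamples to it, and to Jantzen's question below, were found in [BNPS0, BNPS2]. They all have $p=2$ or $p=3$.

The September 2026 survey [BNPS4, §4.1] records that the Humphreys–Verma conjecture "is still open for all $p$, and may well hold in full generality".

### New results

Let $p$ be odd and let $G=\mathrm{Sp}_{2p+2}$. Number the fundamental weights $\omega_1,\dots,\omega_{p+1}$ so that $L(\omega_1)$ is the natural module. Put
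$$
\lambda=(p-3)(\omega_1+\omega_3+\dots+\omega_p)+(\omega_2+\omega_4+\dots+\omega_{p-1})\in X_1 .
$$

**Theorem A.** *The module $Q_1(\lambda)$ does not extend to $G$.*

*More generally, let $r\ge1$, $\kappa\in X_{r-1}$ and $Q=Q_r(\kappa+p^{r-1}\lambda)$. If $Q^{\oplus d}$ extends to $G$, to $G_{r+1}$, or to $U^{[r]}(G)$, then $p$ divides $d$.*

The smallest case is $Q_1(\omega_2)$ for $\mathrm{Sp}_8$ in characteristic $3$.

**Corollary B.** *Let $p$ be an odd prime, $n\ge p+1$ and $r\ge1$. Then the Humphreys–Verma conjecture and the tilting module conjecture both fail for the $r$-th Frobenius kernel of $\mathrm{Sp}_{2n}$.*

For $\mathrm{Sp}_{2p+2}$ we have $p=h/2-1$. So a hypothesis on $p$ that is linear in $h$ cannot be avoided in either conjecture. The bound $2h-4$ is optimal up to an asymptotic factor of at most four.

Jantzen [J80] asked whether every Weyl module has a filtration with quotients $L(\mu)\otimes\Delta(\xi)^{(1)}$, where $\mu\in X_1$ and $\xi$ is dominant. The characters of these modules form a basis of the character ring.

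**Theorem C.** *There is a Weyl module $\Delta(\gamma)$ for $\mathrm{Sp}_{2p+2}$ whose character, written in this basis, has coefficient $-1$ at $L(\lambda)\otimes\Delta(\omega_1)^{(1)}$.*

The paper does not decide the Humphreys–Verma conjecture for $p=2$, for other root systems, or for $p\ge h$.

### Method

The Weyl module $\Delta(\omega_3)$ has two composition factors, $L(\omega_3)$ and $L(\omega_1)$. In §3 we find a Weyl module whose only composition factor of the form $L(\lambda+p\xi)$ is a single copy of $L(\lambda+p\omega_3)$. In §4 we glue it to $\Delta(\lambda+p\omega_3)$ over the Witt vectors.

If $Q_1(\lambda)$ extended to $G$, the exact functor $\operatorname{Hom}_{G_1}(Q_1(\lambda),-)$ would turn the glued module into a non-split extension of $L(\omega_3)$ by $\nabla(\omega_3)$. No such extension exists.

This functor, the sum formula, and non-simple fundamental Weyl modules also play a role in the counterexamples of [BNPS0, BNPS2]. The gluing is modelled on the projective modules of a Brauer tree order. No computer calculation is used.

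## 2. Notation and quoted results

From now on, $p=2m+1$, $n=p+1$ and $G=\mathrm{Sp}_{2n}$. Modules over $k$ are finite-dimensional. Our general reference is [J].

The weight lattice is $X=\mathbb Z^n$, with basis $\varepsilon_1,\dots,\varepsilon_n$. The roots are $\pm\varepsilon_i\pm\varepsilon_j$ for $i\ne j$, and $\pm2\varepsilon_i$. The root lattice consists of the vectors with even coordinate sum. We have $\omega_j=\varepsilon_1+\dots+\varepsilon_j$ and $\rho=(n,\dots,1)$, so
$$
\lambda+\rho=\big((m+1)p-1,\ mp+1,\ mp-1,\ \dots,\ p+1,\ p-1,\ 1\big). \tag{2.1}
$$
We write $\Delta(\mu)$ and $\nabla(\mu)$ for the Weyl and induced modules, $\chi(\mu)$ for their common character, and $E^{(r)}$ for the $r$-th Frobenius twist of $E$.

### Twisted tensor products

For $\mu\in X_1$ and $\xi$ dominant, Steinberg's theorem gives $L(\mu+p\xi)=L(\mu)\otimes L(\xi)^{(1)}$. We say that this simple module has *type $\mu$*. There are $G$-homomorphisms
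$$
\Delta(\mu+p\xi)\twoheadrightarrow L(\mu)\otimes\Delta(\xi)^{(1)},\qquad
L(\mu)\otimes\nabla(\xi)^{(1)}\hookrightarrow\nabla(\mu+p\xi). \tag{2.2}
$$
Indeed, taking $G_1$-homomorphisms first shows that $L(\mu)\otimes\nabla(\xi)^{(1)}$ has simple socle $L(\mu+p\xi)$. Its highest weight is $\mu+p\xi$, so it embeds in $\nabla(\mu+p\xi)$. The surjection is dual to this embedding.

### Lattices and the sum formula

For the following facts see [J, II.1.20 and II.8]. Let $O$ be the ring of Witt vectors of $k$, and let $K$ be its fraction field. Let $V_K(\mu)$ be the simple $G_K$-module with highest weight vector $v^+$ of weight $\mu$.

A $\operatorname{Dist}(G_O)$-stable lattice in a $G_K$-module is the sum of its weight spaces. Its reduction modulo $p$ is a $G$-module with the same character.

Put $\Delta_O(\mu)=\operatorname{Dist}(G_O)v^+$. Let $\nabla_O(\mu)\supseteq\Delta_O(\mu)$ be its dual lattice for the contravariant form with $(v^+,v^+)=1$. These lattices reduce to $\Delta(\mu)$ and $\nabla(\mu)$.

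Define a linear operator $J$ on characters by letting $J\chi(\mu)$ be the sum of the characters of the composition factors of $\nabla_O(\mu)/\Delta_O(\mu)$. This is the usual Jantzen sum $\sum_{i>0}\operatorname{ch}\Delta(\mu)^i$. It has the following property.

**(P)** For $\mu'\ne\mu$, the coefficient of $\operatorname{ch}L(\mu')$ in $J\chi(\mu)$ is at least $[\Delta(\mu):L(\mu')]$. It is zero if that multiplicity is zero.

For $x\in X$ put $[x]=\chi(x-\rho)$. Then $[wx]=\operatorname{sgn}(w)[x]$ for $w$ in the Weyl group. Let $\nu$ be the $p$-adic valuation. The Jantzen sum formula [J, II.8.19], which holds for every $p$, says that whenever $[x]\ne0$,
$$
J[x]=-\sum_{\alpha}\ \sum_{0<tp<\langle x,\alpha^\vee\rangle}\nu(tp)\,[x-tp\alpha]. \tag{2.3}
$$
Here $\alpha$ runs over all roots and $t$ over integers. For dominant $x$ this is the usual formula, because $[s_\alpha x+tp\alpha]=-[x-tp\alpha]$. The general case follows because both sides are alternating under the Weyl group.

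### Higher enveloping algebras

Put $D=\operatorname{Dist}(G_r)$, with augmentation ideal $D^+$. We use these facts from [W1, §4] and [W2, §3 and §4.1].

* $U^{[r]}(G)$ is a cocommutative Hopf algebra containing $D$ as a normal Hopf subalgebra.
* There is a Hopf surjection $U^{[r]}(G)\to\operatorname{Dist}(G_{r+1})$ that is the identity on $D$. Thus $G$-modules and $G_{r+1}$-modules are $U^{[r]}(G)$-modules.
* The Frobenius map induces a Hopf isomorphism $U^{[r]}(G)/U^{[r]}(G)D^+\cong U(\mathfrak g)$. For a $G$-module $E$, it identifies $E^{(r)}$ with the $\mathfrak g$-module $E$.

A reader interested only in $G$ and $G_{r+1}$ may replace $U^{[r]}(G)$ by $\operatorname{Dist}(G_{r+1})$ throughout. The quotient is then the restricted enveloping algebra of $\mathfrak g$.

## 3. A calculation with the sum formula

For an integer $a$ put $\hat a=a+1/p$. For $\mathbf a=(a_1,\dots,a_n)\in\mathbb Z^n$ put
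$$
\langle\mathbf a\rangle=[pa_1+1,\dots,pa_n+1].
$$
Since $p$ is odd, the numbers $|pa+1|$ for $a\in\mathbb Z$ are positive and pairwise distinct. So $\langle\mathbf a\rangle$ is alternating in the $a_i$, and it vanishes only when two of them coincide. Let
$$
I=\{-m-2,\dots,m+2\}=\{a\in\mathbb Z:\ |\hat a|\le m+2+1/p\}.
$$
This set has $n+3$ elements.

Let $C\subset I$ be a three-element subset. We call its elements *holes*. Let $\mu_C$ be the dominant weight such that $\mu_C+\rho$ lists the numbers $|pa+1|$, $a\in I\setminus C$, in decreasing order. Distinct sets $C$ give distinct weights. If $\mathbf a$ lists $I\setminus C$ in any order, then $\langle\mathbf a\rangle=\pm\chi(\mu_C)$.

By (2.1), $\lambda$ corresponds to $I\setminus C=\{-m-1,\dots,m\}$. Adding $p$ to the $2i+1$ largest coordinates of $\lambda+\rho$ gives
$$
\lambda+p\omega_{2i+1}=\mu_{\{m+2,\ m+1-i,\ -(m+1-i)\}}\qquad(0\le i\le m). \tag{3.1}
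$$
We shall use three weights:
$$
\begin{aligned}
\gamma&=\mu_{\{m+1,\ m,\ 1-m\}},\\
\sigma&=\mu_{\{m+2,\ m,\ -m\}}=\lambda+p\omega_3,\\
\tau&=\mu_{\{m+2,\ m+1,\ -m-1\}}=\lambda+p\omega_1 .
\end{aligned}
$$

**Lemma 3.1.** *Let $\mathbf a$ list $I\setminus C$. Then $J\langle\mathbf a\rangle=\Sigma_1+\Sigma_2$, with $\Sigma_1$ and $\Sigma_2$ as follows.*

1. *We have*
$$\Sigma_1=\sum_{c,c',t}\big(\nu(c-c'+t)-\nu(t)\big)\,\langle\mathbf a_{c,c',t}\rangle .$$
*The sum is over holes $c>c'$ and integers $t\ge1$ such that $c+t$ and $c'-t$ lie in $I\setminus C$. The vector $\mathbf a_{c,c',t}$ is obtained from $\mathbf a$ by replacing the entry $c+t$ by $c$ and the entry $c'-t$ by $c'$.*

2. *$\Sigma_2$ is an integer combination of characters $\chi(\mu_{C'})$. Each $C'\subset I$ arises from $C$ by replacing two holes $c,c'$ by $c+u,c'+u$, for an integer $u$ with $|\hat c+\hat c'+2u|>|\hat c+\hat c'|$.*

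*Proof.* Each term of (2.3) has coefficient $-\nu(tp)$ and is of one of three kinds. In the table, $s=\pm1$ and $i\neq j$.

| Kind | Root | Range of $t$ | New entries |
|---|---|---|---|
| (a) | $\varepsilon_i-\varepsilon_j$ | $0<t<a_i-a_j$ | $a_i-t,\ \ a_j+t$ |
| (b) | $s(\varepsilon_i+\varepsilon_j)$ | $0<t<s(\hat a_i+\hat a_j)$ | $a_i-st,\ \ a_j-st$ |
| (c) | $2s\varepsilon_i$ | $0<t<s\hat a_i$ | $a_i-2st$ |

Every new entry $b$ satisfies $|\hat b|<\max_l|\hat a_l|$, so it lies in $I$.

In kind (a), the new entries lie strictly between $a_j$ and $a_i$. The term is therefore nonzero exactly when they are two distinct holes $c>c'$. The parameters $t$ and $a_i-a_j-t$ give the same entries in opposite orders. If $t$ is the smaller parameter, the other is $c-c'+t$. Adding these two terms gives the corresponding term of $\Sigma_1$.

Next consider a term of kind (b) with $a_i-st=a_j$, after interchanging $i$ and $j$ if necessary. Its range condition is $t<s(2\hat a_i-st)$, which is equivalent to $t<s\hat a_i$. Its vector differs by one transposition from that of the term of kind (c) with the same $i,s,t$. So these terms of kind (b) cancel exactly the terms of kind (c) for which $a_i-st$ is an entry of $\mathbf a$.

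The remaining nonzero terms are of two sorts.

* In kind (b), both $c=a_i-st$ and $c'=a_j-st$ are holes.
* In kind (c), both $c=a_i-st$ and $c'=a_i-2st$ are holes.

In either case the new set of holes is obtained by replacing $c,c'$ by $c+st,c'+st$. In either case the range condition reads $s(\hat c+\hat c')+t>0$. Hence
$$
(\hat c+\hat c'+2st)^2-(\hat c+\hat c')^2=4t\big(s(\hat c+\hat c')+t\big)>0 .
$$
These terms make up $\Sigma_2$. ∎

The next invariant will let us discard $\Sigma_2$. For $C=\{c,c',c''\}$, let $\eta(C)$ be the maximum of $\pm\hat c\pm\hat c'\pm\hat c''$ over the four sign choices with an even number of minus signs. For any labelling of the holes,
$$
\eta(C)=\max\big(|\hat c+\hat c'|+\hat c'',\ \ |\hat c-\hat c'|-\hat c''\big). \tag{3.2}
$$

**Lemma 3.2.** *Every composition factor of $\Delta(\mu_C)$ has the form $L(\mu_{C'})$ with $\eta(C')\ge\eta(C)$.*

*Proof.* Each term in Lemma 3.1 changes two holes $c,c'$. It preserves one of $|\hat c+\hat c'|$ and $|\hat c-\hat c'|$, and strictly increases the other. By (3.2), it does not decrease $\eta$. It also strictly increases $\sum_{c\in C}\hat c^{\,2}$.

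By (P), every composition factor of $\Delta(\mu_C)$ other than $L(\mu_C)$ occurs in a Weyl module whose character appears in $J\chi(\mu_C)$. There are finitely many sets $C$, so the lemma follows by descending induction on $\sum_{c\in C}\hat c^{\,2}$. ∎

**Proposition 3.3.**

1. *$\Delta(\gamma)$ has exactly one composition factor of type $\lambda$, namely $L(\sigma)$, with multiplicity one.*
2. *The composition factors of type $\lambda$ in $\Delta(\sigma)$ are $L(\sigma)$ and $L(\tau)$, each with multiplicity one.*
3. *The coefficient of $\operatorname{ch}L(\tau)$ in $J\chi(\sigma)$ is $1$.*

*Proof.* Put $\eta_0=m+2+3/p$. Write $\equiv$ for congruence modulo the span of the characters $\operatorname{ch}L(\mu_C)$ with $\eta(C)>\eta_0$. By Lemma 3.2, $\chi(\mu_C)\equiv0$ whenever $\eta(C)>\eta_0$.

*Step 1: discarding $\Sigma_2$.* Let $C$ be the set of holes of $\gamma$ or of one of the weights (3.1). Its elements sum to $m+2$, and any two of them have non-negative sum. Hence $\eta(C)=\sum_{c\in C}\hat c=\eta_0$. By (3.2), every set $C'$ occurring in $\Sigma_2$ satisfies
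$$\eta(C')\ge|\hat c+\hat c'+2u|+\hat c''>\eta_0 .$$
So $\Sigma_2\equiv0$ for these sets $C$.

*Step 2: listing $\Sigma_1$.*

* For $\tau$ there are no terms, since all elements of $I$ above $m$ are holes.
* For $\sigma$ the only term has $(c,c',t)=(m,-m,1)$. Its coefficient is $\nu(p)=1$.
* For $\gamma$ we must have $c+t=m+2$. The candidates for $(c,c',t)$ are $(m+1,m,1)$, $(m+1,1-m,1)$ and $(m,1-m,2)$. Their coefficients are $\nu(2)=0$, $\nu(p)=1$ and $\nu(p)-\nu(2)=1$.

Let $\mathbf b$ list the $n-3$ elements of $I\setminus\{m+2,\,m+1,\,m,\,1-m,\,-m,\,-m-1\}$. Put
$$
\begin{aligned}
\psi_\gamma&=\langle m+2,\ -m,\ -m-1,\ \mathbf b\rangle=\pm\chi(\gamma),\\
\psi_\sigma&=\langle m+1,\ 1-m,\ -m-1,\ \mathbf b\rangle=\pm\chi(\sigma),\\
\psi_\tau&=\langle m,\ 1-m,\ -m,\ \mathbf b\rangle=\pm\chi(\tau).
\end{aligned}
$$
The last term listed for $\gamma$ is $\langle m,-m,1-m,\mathbf b\rangle=-\psi_\tau$. Therefore
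$$
J\psi_\tau\equiv0,\qquad J\psi_\sigma\equiv\psi_\tau,\qquad J\psi_\gamma\equiv\psi_\sigma-\psi_\tau. \tag{3.3}
$$

*Step 3: multiplicities.* The first congruence and (P) give $\chi(\tau)\equiv\operatorname{ch}L(\tau)$.

The second then gives $J\chi(\sigma)\equiv\pm\operatorname{ch}L(\tau)$, and the sign is positive by (P). This proves (3). It also shows that $\psi_\sigma$ and $\psi_\tau$ carry the same sign, and that
$$
\chi(\sigma)\equiv\operatorname{ch}L(\sigma)+\operatorname{ch}L(\tau). \tag{3.4}
$$
Hence $\psi_\sigma-\psi_\tau\equiv\pm\operatorname{ch}L(\sigma)$. The third congruence and (P) now give
$$
\chi(\gamma)\equiv\operatorname{ch}L(\gamma)+\operatorname{ch}L(\sigma). \tag{3.5}
$$

*Step 4: no factor of type $\lambda$ has been discarded.* Let $L(\lambda+p\xi)$ be a composition factor of $\Delta(\gamma)$ or $\Delta(\sigma)$. By Lemma 3.2, the first coordinate of $\lambda+p\xi+\rho$ is at most $(m+2)p+1$. By (2.1) this forces $\xi_1\le1$, so $\xi$ is zero or a fundamental weight.

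The weight $\lambda+p\xi$ is congruent to $\sigma$ modulo the root lattice, so $\xi=\omega_j$ with $j$ odd. Thus $\lambda+p\xi$ is one of the weights (3.1). These all have $\eta=\eta_0$, and none of them is $\gamma$. Statements (1) and (2) now follow from (3.5) and (3.4). ∎

**Example.** For $p=3$, the vectors $\gamma+\rho$, $\sigma+\rho$ and $\tau+\rho$ are $(10,8,5,2)$, $(8,7,5,1)$ and $(8,4,2,1)$. In particular $\gamma=\omega_1+2\omega_2+2\omega_3+\omega_4$. The full sums are
$$
\begin{aligned}
J[8,7,5,1]={}&[8,4,2,1]+\big\{[8,7,4,2]-[8,5,4,2]+[7,5,4,1]\big\},\\
J[10,8,5,2]={}&[8,7,5,1]-[8,4,2,1]\\
&+\big\{[10,8,4,1]+2[10,7,5,1]+[10,7,4,2]-2[10,4,2,1]-[8,5,4,2]\big\}.
\end{aligned}
$$
In each case the braces enclose $\Sigma_2$.

From now on we abbreviate
$$
V=L(\omega_1),\qquad L=L(\omega_3),\qquad \Delta=\Delta(\omega_3),\qquad\nabla=\nabla(\omega_3).
$$

**Lemma 3.4.** *The composition factors of $\Delta$ are $L$ and $V$, each with multiplicity one.*

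*Proof.* This is well known; here is a short argument. The only dominant weight strictly below $\omega_3$ is $\omega_1$, and $\operatorname{ch}\Lambda^3V=\chi(\omega_3)+\operatorname{ch}V$.

Wedging with the invariant bivector and contracting with the symplectic form give nonzero maps $V\to\Lambda^3V\to V$. Their composite is multiplication by $\pm(n-1)$, which is zero in $k$. So $V$ occurs at least twice in $\Lambda^3V$, and hence at least once in $\Delta$. It occurs at most once in $\Delta$, by (2.2) and Proposition 3.3(2). ∎

**Proof of Theorem C.** By Steinberg's theorem there is a unique expression
$$\chi(\gamma)=\sum_{\mu\in X_1}\operatorname{ch}L(\mu)\cdot\phi_\mu^{(1)}$$
with characters $\phi_\mu$. By Proposition 3.3(1) and Lemma 3.4,
$$\phi_\lambda=\operatorname{ch}L=\chi(\omega_3)-\chi(\omega_1).\qquad∎$$

## 4. Gluing two Weyl lattices

**Proposition 4.1.** *There are $G$-modules $M\subset N$ with the following properties.*

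1. *$\operatorname{ch}M=\chi(\sigma)$ and $\operatorname{ch}(N/M)=\chi(\gamma)$.*
2. *There is a surjection $N\to\Delta(\sigma)$ that maps $M$ into the radical of $\Delta(\sigma)$.*
3. *There is a homomorphism $M\to\nabla(\sigma)$ whose image has both $L(\sigma)$ and $L(\tau)$ as composition factors.*

*Proof.* Let $\Gamma$ be the image of $\operatorname{Dist}(G_O)$ in
$$\operatorname{End}_K V_K(\gamma)\times\operatorname{End}_K V_K(\sigma).$$
It stabilises a lattice, so it is a finitely generated $O$-module. By the density theorem it spans the whole product over $K$.

Since $O$ is complete, there are primitive idempotents $e,f\in\Gamma$ such that $\Gamma e$ and $\Gamma f$ are the projective covers of $L(\sigma)$ and $L(\tau)$. For a $\Gamma$-module $Y$ of finite length, the $O$-lengths of $eY$ and $fY$ are $[Y:L(\sigma)]$ and $[Y:L(\tau)]$. Applying this to reductions of lattices, Proposition 3.3(1) and (2) give
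$$
\dim eV_K(\gamma)=\dim eV_K(\sigma)=\dim fV_K(\sigma)=1,\qquad fV_K(\gamma)=0. \tag{4.1}
$$
By Proposition 3.3(3), $f\nabla_O(\sigma)/f\Delta_O(\sigma)$ has length one. Both $O$-modules have rank one, so
$$
f\Delta_O(\sigma)=p\,f\nabla_O(\sigma). \tag{4.2}
$$

Let $P=\Gamma e$. It is indecomposable, and by (4.1) it is a lattice in $V_K(\gamma)\oplus V_K(\sigma)$. The module $\Delta_O(\sigma)$ has simple head $L(\sigma)$, so there is a surjection $\pi:P\to\Delta_O(\sigma)$. After rescaling the second summand, we may assume that $\pi$ is the projection to $V_K(\sigma)$.

Put $P'=P\cap V_K(\sigma)$, so that $P'\subseteq\Delta_O(\sigma)$. Define
$$N=P/pP,\qquad M=P'/pP'.$$
The quotient $P/P'$ is a lattice in $V_K(\gamma)$. Hence $M$ embeds in $N$, and (1) holds.

If $P'$ were all of $\Delta_O(\sigma)$, then $\pi$ would split. This is impossible, because $P$ is indecomposable and $\ker\pi\neq0$. So $P'$ lies in the unique maximal submodule of $\Delta_O(\sigma)$. Reducing $\pi$ modulo $p$ gives (2).

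In particular, the $\sigma$-weight space of $P'$ lies in $pOv^+$. Let $x\in P'$ and $u\in\operatorname{Dist}(G_O)$, and let $u\mapsto u^*$ be the anti-involution defining the contravariant form. Then
$$(x,uv^+)=(u^*x,v^+)\in pO .$$
Thus $P'\subseteq p\nabla_O(\sigma)$.

On the other hand, $fV_K(\gamma)=0$ implies $fP\subseteq P'$. With (4.2) this gives
$$
fP'=fP=\pi(fP)=f\Delta_O(\sigma)=p\,f\nabla_O(\sigma).
$$
Division by $p$ is therefore a homomorphism $P'\to\nabla_O(\sigma)$ that maps $fP'$ onto $f\nabla_O(\sigma)$. The image of its reduction $M\to\nabla(\sigma)$ has $L(\tau)$ as a composition factor. Being nonzero, the image also contains the socle $L(\sigma)$. This proves (3). ∎

## 5. Extensions over the Lie algebra

By Lemma 3.4 there are exact sequences of $G$-modules
$$
0\to V\to\Delta\to L\to0,\qquad 0\to L\to\nabla\xrightarrow{\ q\ }V\to0 .
$$
Let $\delta$ be the class of the first sequence.

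Over $G$, it is standard that $\delta\ne0$ and that $\operatorname{Ext}^1_G(L,\nabla)=0$ [J, II.2.14 and II.4.13]. These two facts suffice to disprove the conjecture. For the statements about $G_{r+1}$ and $U^{[r]}(G)$ we need them over $\mathfrak g$. Below, $\operatorname{Ext}_{\mathfrak g}$ is taken over the ordinary enveloping algebra $U(\mathfrak g)$.

**Lemma 5.1.** *The class $\delta$ is nonzero in $\operatorname{Ext}^1_{\mathfrak g}(L,V)$, and $\operatorname{Ext}^1_{\mathfrak g}(L,\nabla)=0$.*

*Proof.* The modules $L$ and $V$ are simple and non-isomorphic over $\mathfrak g$. So $\operatorname{Hom}_{\mathfrak g}(L,\Delta)$ has dimension at most one, and $G$ acts trivially on it. It therefore equals $\operatorname{Hom}_G(L,\Delta)=0$. This proves the first claim.

Put $E=\operatorname{Hom}_k(L,\nabla)$. Then $E^{\mathfrak g}=k$ and $\operatorname{Ext}^1_{\mathfrak g}(L,\nabla)=H^1(\mathfrak g,E)$. Every weight of $E$ has even coordinate sum, and all its coordinates lie in $[-2,2]$.

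The group $G$ acts on $H^1(\mathfrak g,E)$, and $\mathfrak g$ acts trivially. So the weights of $H^1(\mathfrak g,E)$ lie in $pX$, and they have even coordinate sum. We show that zero is the only possible weight.

Let $\xi\in pX$ be nonzero with even coordinate sum, and let $z:\mathfrak g\to E$ be a cocycle of weight $\xi$. Thus $z(\mathfrak g_\beta)\subseteq E_{\xi+\beta}$ for every weight $\beta$ of $\mathfrak g$.

* If some $|\xi_i|\ge2p$, then no $\xi+\beta$ is a weight of $E$. So $z=0$.
* Otherwise there are $i\ne j$ with $|\xi_i|=|\xi_j|=p$. Then $z$ vanishes on every weight space except possibly $\mathfrak g_\beta$, where $\beta=-(\xi_i\varepsilon_i+\xi_j\varepsilon_j)/p$. For $l\ne i,j$ we have
$$\mathfrak g_\beta=[\mathfrak g_{\beta_i\varepsilon_i+\varepsilon_l},\ \mathfrak g_{\beta_j\varepsilon_j-\varepsilon_l}].$$
The kernel of a cocycle is a subalgebra, so again $z=0$.

Hence $G$ acts trivially on $H^1(\mathfrak g,E)$.

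Hochschild's sequence ([Ho]; see [J, I.9.19]) is a $G$-equivariant exact sequence
$$
0\to H^1(G_1,E)\to H^1(\mathfrak g,E)\to(\mathfrak g^*)^{(1)}\otimes E^{\mathfrak g}.
$$
Since $p$ is odd, $[\mathfrak g,\mathfrak g]=\mathfrak g$, so the last term has no nonzero $G$-invariants. Therefore $H^1(\mathfrak g,E)=H^1(G_1,E)^G$.

Finally, the five-term sequence for the normal subgroup $G_1$ contains the exact piece
$$
H^1(G,E)\to H^1(G_1,E)^G\to H^2(G/G_1,k).
$$
The left term is $\operatorname{Ext}^1_G(L,\nabla)=0$. The right term is zero by Kempf's vanishing theorem, since $G/G_1\cong G$. ∎

## 6. Proofs of Theorem A and Corollary B

Let $\mathcal K$ be the Serre subcategory of $G$-modules with no composition factor of type $\lambda$. Let $\mathcal A$ be the quotient of the category of $G$-modules by $\mathcal K$. We use the following standard properties.

* The quotient functor is exact, and it inverts every map whose kernel and cokernel lie in $\mathcal K$.
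* The simple modules of type $\lambda$ remain simple and pairwise non-isomorphic in $\mathcal A$, with endomorphism ring $k$.
* Every exact $k$-linear functor that kills $\mathcal K$ factors through an exact $k$-linear functor on $\mathcal A$.

For a $G$-module $E$, let $\iota E$ be the object $L(\lambda)\otimes E^{(1)}$ of $\mathcal A$. The functor $\iota$ is exact.

**Lemma 6.1.** *There is a class $y\in\operatorname{Ext}^1_{\mathcal A}(\iota L,\iota\nabla)$ such that $(\iota q)_*\,y=\iota\delta$.*

*Proof.* By Proposition 3.3(2) and Lemma 3.4, the maps (2.2) give isomorphisms $\Delta(\sigma)\cong\iota\Delta$ and $\nabla(\sigma)\cong\iota\nabla$ in $\mathcal A$. The first identifies the radical of $\Delta(\sigma)$ with $\iota V$.

Take $M\subset N$ as in Proposition 4.1. Both $M$ and $\nabla(\sigma)$ have exactly two composition factors of type $\lambda$, and both factors occur in the image of $M\to\nabla(\sigma)$. So $M\cong\iota\nabla$ in $\mathcal A$. By Proposition 3.3(1), $N/M\cong\iota L$ in $\mathcal A$.

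Proposition 4.1(2) now gives a commutative diagram in $\mathcal A$ with exact rows:
$$
\begin{array}{ccccccccc}
0&\to&\iota\nabla&\to&N&\to&\iota L&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\iota V&\to&\iota\Delta&\to&\iota L&\to&0 .
\end{array}
$$
The middle arrow is surjective, so the right arrow is an isomorphism. We choose the identification $N/M\cong\iota L$ so that it is the identity.

The left arrow kills $\iota L\subset\iota\nabla$, so it equals $c\cdot\iota q$ for some $c\in k$. Take $y$ to be $c$ times the class of the top row. ∎

**Proof of Theorem A.** Modules for $G$ and for $G_{r+1}$ are $U^{[r]}(G)$-modules. So it suffices to consider a $U^{[r]}(G)$-module $\widetilde Q$ whose restriction to $D=\operatorname{Dist}(G_r)$ is $Q^{\oplus d}$. For a $G$-module $Y$ put
$$
F(Y)=\operatorname{Hom}_D\big(\widetilde Q,\ L(\kappa)\otimes Y^{(r-1)}\big).
$$
This is the space of $D$-invariants in a $U^{[r]}(G)$-module. Since $D$ is normal, it is a module for $U^{[r]}(G)/U^{[r]}(G)D^+=U(\mathfrak g)$. The functor $F$ is exact because $Q$ is projective over $D$.

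For $\mu\in X_1$ and a $G$-module $E$, Steinberg's theorem gives
$$
L(\kappa)\otimes\big(L(\mu)\otimes E^{(1)}\big)^{(r-1)}=L(\kappa+p^{r-1}\mu)\otimes E^{(r)}.
$$
As $D$ acts trivially on $E^{(r)}$, we obtain an isomorphism of $\mathfrak g$-modules, natural in $E$:
$$
F\big(L(\mu)\otimes E^{(1)}\big)\cong\operatorname{Hom}_D\big(\widetilde Q,L(\kappa+p^{r-1}\mu)\big)\otimes E .
$$
The first tensor factor is zero for $\mu\ne\lambda$. For $\mu=\lambda$ it is a $\mathfrak g$-module $B$ of dimension $d$. Thus $F$ factors through $\mathcal A$, and $F(\iota E)\cong B\otimes E$ naturally in $E$.

Applying $F$ to Lemma 6.1 gives
$$
(1_B\otimes q)_*\,F(y)=1_B\otimes\delta\qquad\text{in }\operatorname{Ext}^1_{\mathfrak g}(B\otimes L,\ B\otimes V). \tag{6.1}
$$
For any $\mathfrak g$-module $E$, the trace $\operatorname{End}_kB\to k$ induces a map
$$
\operatorname{Ext}^1_{\mathfrak g}(B\otimes L,B\otimes E)=H^1\big(\mathfrak g,\ \operatorname{End}_kB\otimes\operatorname{Hom}_k(L,E)\big)\xrightarrow{\ \operatorname{tr}\ }\operatorname{Ext}^1_{\mathfrak g}(L,E),
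$$
which is natural in $E$. Applying it to (6.1), we get
$$
q_*\big(\operatorname{tr}F(y)\big)=d\cdot\delta\qquad\text{in }\operatorname{Ext}^1_{\mathfrak g}(L,V).
$$
By Lemma 5.1, the class $\operatorname{tr}F(y)\in\operatorname{Ext}^1_{\mathfrak g}(L,\nabla)$ is zero, while $\delta\ne0$. Hence $d=0$ in $k$, that is, $p\mid d$. ∎

**Proof of Corollary B.** Let $G'=\mathrm{Sp}_{2n'}$ with $n'\ge p+1$. Let $T'$ be its maximal torus and $\rho'$ its half-sum of positive roots. Let $S$ consist of the last $p+1$ simple roots. The corresponding Levi subgroup is $H=\mathbb G_m^{\,n'-p-1}\times G$. Write $w_0$ and $w_S$ for the longest elements of the Weyl groups of $G'$ and $H$.

We use a result of Donkin ([Do, Proposition 2.7]; see also [BNPS4, §5.2] and [J, II.11.6]). Let $\theta$ be a $p^r$-restricted weight of $G'$, and let $\widehat Q$ be the injective hull of $L((p^r-1)\rho'+w_0\theta)$ over $G'_rT'$. Then $\widehat Q$ has highest weight $(p^r-1)\rho'+\theta$. The sum of its weight spaces with weights in
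$$(p^r-1)\rho'+\theta+\mathbb ZS$$
is the injective hull, over $H_rT'$, of the simple module of highest weight $(p^r-1)\rho'+w_S\theta$.

Choose a $p^r$-restricted weight $\lambda'$ of $G'$ whose restriction to the torus of $G$ is $p^{r-1}\lambda$. Put $\theta=(p^r-1)\rho'-\lambda'$. Here $w_0=-1$, and $w_S$ acts as $-1$ on the weights of $G$.

Suppose that $Q_r(\lambda')$ extends to a $G'$-module. The $G'_r$-socle of the extension is a $G'$-submodule, and it is $L(\lambda')$ by Steinberg's theorem. So the extension restricts to $\widehat Q$ over $G'_rT'$. The sum of weight spaces above is stable under $H$, and hence under $G$. Over $G_r$ it is $Q_r(p^{r-1}\lambda)$. This contradicts Theorem A with $\kappa=0$ and $d=1$.

The tilting module conjecture implies the Humphreys–Verma conjecture, so it fails as well. ∎
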